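\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{propositionA}[theoremA]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\pt}{\partial_t}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{Gaussian equivalence of the invariant measure\\ for the stochastic damped cubic wave equation}
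\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the damped cubic wave equation on $\T^d$, $d=2,3$, forced by $\jb\nabla^{-s}$ applied to space-time white noise. For every $s>\frac d2-1$, which is the whole range where solutions are functions, we prove that the stationary law is unique and is equivalent to the Gaussian invariant measure of the linear equation. For $d=2$ this answers a question of Forlano and Tolomeo. The proof combines multilinear smoothing, obtained from a lattice counting estimate, with integration by parts on dyadic frequency blocks.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the long-time statistics of the stochastic damped nonlinear wave equation
\begin{equation}\label{eq:main}
Lu+u^3=\sqrt2\,\jb\nabla^{-s}\xi,\qquad L=\pt^2+\pt+1-\Delta ,
\end{equation}
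on the torus $\T^d$, $d\in\{2,3\}$. Here $\xi$ is space-time white noise and $\jb\nabla=\sqrt{1-\Delta}$. Without the cubic term, the pair $(u,\pt u)$ has the Gaussian invariant measure
\[
\mu_s(\mathrm du\,\mathrm dp)\ \propto\ \exp\Bigl(-\tfrac12\|u\|_{H^{s+1}}^2-\tfrac12\|p\|_{H^s}^2\Bigr)\dd u\dd p .
\]
Under $\mu_s$ the field $u$ has every regularity below
\[
a:=s+1-\tfrac d2 ,
\]
and it is a function precisely when $a>0$.

For $s=0$, the renormalized equation is a Langevin dynamics and has an explicit Gibbs measure. For $s>0$ the noise and the damping are out of balance, and no formula for the invariant measure is available. We ask whether the nonlinearity changes the null sets of the stationary state.

Forlano and Tolomeo \cite{FTa} proved that for $d=2$ and $s>0$ there is exactly one invariant measure $\rho_s$. In \cite{FTb} they showed that the solution started from $\mu_s$ has an absolutely continuous law at each finite time, and they asked whether $\rho_s\ll\mu_s$. As they explain, the finite-time statement does not imply the stationary one, because \eqref{eq:main} is not strong Feller. To our knowledge the question has remained open for every $s>0$, and nothing of this kind is known for $d=3$.

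The parabolic theory is better developed. Drifts with values in the Cameron--Martin space are treated in \cite{BR}. The time-shifted Girsanov method of \cite{MS} goes further, and Coe, Hairer and Tolomeo \cite{CHT} extended it to the two-dimensional Navier--Stokes equations. For singular equations, equivalence may fail \cite{HKN}. For deterministic wave equations, quasi-invariance of $\mu_s$ at finite times was proved with modified energies in \cite{OT,GOTW,STX,FTb}; in three dimensions these works require $s>\frac52$. Mixing for the three-dimensional damped cubic equation with degenerate noise is studied in \cite{LL}.

Our main tool comes from the local theory of singular wave equations. The Duhamel integral of a product of random waves is smoother than power counting predicts, because few frequency configurations are resonant. This multilinear smoothing was used in \cite{GKO} and reduced to lattice counting in \cite{Bri}. Li and Ren \cite{LR} applied it to the undamped equation on $\T^2$ with $s=-\alpha$, obtaining local solutions for $\alpha<\frac38$. We apply their scheme, which consists of a rough/regular decomposition, chaos expansions and counting of near-resonances, to the logarithmic derivative of the invariant measure.

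\subsection{Overview of the analysis}

Write $u=\Psi+v$, where $\Psi$ is the stationary solution of the linear equation. The remainder $v$ has regularity just below $1+a$. The Cameron--Martin space requires $1+s\ge 1+a$, so Girsanov's theorem does not apply to the full equation.

We instead compare the modes in one block $K<|n|\le2K$ with an independent Gaussian sample. We show that the total variation error is $O(K^{-\kappa})$, which is summable over dyadic $K$. The comparison rests on an integration by parts formula, and three points need attention.

First, the block needs a time of order $\log K$ to forget its past. Over such a time the linearized flow may grow by a large power of $K$. As in \cite{HM}, we use the noise to prescribe the variation of the lower modes, here those with $|n|\le8K$. The other modes are stable.

Second, the potential $3u^2$ rotates each mode of the block by an angle of order $K^{-1}$. The resulting displacement is not small in the Cameron--Martin norm. We let the variation follow this rotation to first order. The large terms then combine into a commutator, which is the cancellation behind the modified energy of \cite{OT}.

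Third, in three dimensions the commutator is still too large when $s\le1$. Multilinear smoothing gains the missing half derivative.

\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
Range & Bound on $v$ in the block, in $H^{s+1}$ & Mechanism & Admissible $\kappa$\\
\hline
$d=2$, $s>0$ & $K^{0+}$ & commutator & $\kappa<\min(s,1)$\\
$d=3$, $s>1$ & $K^{1/2+}$ & commutator; counting improves $\kappa$ & $\kappa<\frac12$\\
$d=3$, $\frac12<s\le1$ & $K^{1/2+}$ & commutator and counting & $\kappa<s-\frac12$\\
\hline
\end{tabular}
\caption{The regimes covered by the proof.}
\end{table}

\section{Main results}

Throughout, $d\in\{2,3\}$ and $s>\frac d2-1$. We set
\[
\kappa_0=\min\bigl(a,\,2-\tfrac d2\bigr)\in(0,1],\qquad \cH^\sigma=H^\sigma\times H^{\sigma-1},\qquad \vec u=(u,\pt u).
\]
Let $\cS(t)$ be the propagator of $Lu=0$, acting on $\vec u$. Let $W$ be a two-sided cylindrical Wiener process on $L^2(\T^d)$ with respect to a filtration $(\mathcal F_t)_{t\in\R}$, and let $\xi=\pt W$. The process
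\[
\vec\Psi(t)=\sqrt2\int_{-\infty}^t\cS(t-r)\bigl(0,\jb\nabla^{-s}\dd W(r)\bigr)
\]
is stationary, with law $\mu_s$ at each time.

\begin{definition}
A \emph{stationary solution} of \eqref{eq:main} is a process $u=\Psi+v$, on some filtered space as above, such that $v$ is adapted, $\vec v\in C(\R;\cH^1)$, $Lv+u^3=0$, and $(\vec\Psi,\vec v)$ is stationary. Its \emph{stationary law} is the law of $\vec u(0)$.
\end{definition}

\subsection{Main theorem}

\begin{theoremA}[Gaussian equivalence]\label{thm:A}
Let $d\in\{2,3\}$ and $s>\frac d2-1$. Stationary solutions of \eqref{eq:main} exist, and they all have the same stationary law $\rho_s$. The measures $\rho_s$ and $\mu_s$ are mutually absolutely continuous.
\end{theoremA}

For $d=2$, the measure $\rho_s$ is invariant and is carried by the phase space of \cite{FTa}, since $\mu_s$ is. It is therefore the unique invariant measure found there, and Theorem~\ref{thm:A} answers the question of \cite{FTb} for all $s>0$. The side length of the torus plays no role in the proofs.

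\begin{remark}
For $s\le\frac d2-1$ the equation needs renormalization, and we make no claim about that regime. The restriction $d\le3$ is natural. If $u^3$ is replaced by $mu$ with $m>0$, the stationary variance of $\hat u(n)$ is multiplied by $(1+m\jb n^{-2})^{-1}$. By Kakutani's theorem, equivalence then holds exactly when $\sum_n\jb n^{-4}<\infty$, that is, when $d\le3$.
\end{remark}

\subsection{Limit theorem for the high frequencies}

Let $P_K$ be the sharp projection onto $|n|\le K$. For a measure $\rho$, let $\rho^{[K]}$ be the product of the marginal of $\rho$ on the modes $|n|\le K$ and the marginal of $\mu_s$ on the modes $|n|>K$.

\begin{theoremA}[Decoupling of the high frequencies]\label{thm:B}
For every $\kappa<\kappa_0$ there is $C$ such that $\|\rho_s-\rho_s^{[K]}\|_{\mathrm{TV}}\le CK^{-\kappa}$ for all dyadic $K$.
\end{theoremA}

\subsection{The stochastic symbols}

Given a large dyadic $K$, we always write $N=8K$. Let $Q=q(\nabla/K)$ be a smooth radial multiplier, equal to $1$ for $K/2\le|n|\le3K$ and supported in $K/4\le|n|\le4K$. Define
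\[
\Lambda=\jb\nabla^{2s},\qquad \Xi=\Lambda P_N\pt\Psi,\qquad G_j=\pt(\Psi^j),\qquad \cO_j=Q\bigl(\Lambda G_j-j\Psi^{j-1}\Xi\bigr)
\]
for $j=1,2,3$. Note that $\cO_1=0$. Let $Y_j$ be the stationary solution of $LY_j=\cO_j$. We write $\cC^\sigma=B^\sigma_{\infty,\infty}$.

\begin{propositionA}[Multilinear smoothing]\label{prop:C}
Let $p<\infty$, $\sigma<a$ and $\kappa<\kappa_0$. Then $G_j(t)\in L^p(\Omega;\cC^{\sigma-1})$ for $j=1,2,3$. For $j=2,3$,
\[
\bigl\|\,\|\pt Y_j(t)\|_{L^\infty}+K\|Y_j(t)\|_{L^\infty}\bigr\|_{L^p(\Omega)}\lesssim K^{s+1-\kappa}.
\]
\end{propositionA}

Power counting, without the cancellation in $\cO_j$ or the counting estimate, gives $K^{s+d/2}$ on the right.

\section{Preliminaries}

\subsection{Conventions and notations}

\begin{itemize}
\item $\T^d=(\R/2\pi\Z)^d$ carries the normalized Lebesgue measure, and $\jb{\cdot,\cdot}$ is the $L^2$ pairing.
\item $(\cdot,\cdot)$ and $|\cdot|$ are the inner product and norm of the Cameron--Martin space $\cH^{s+1}$.
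\item $\phi_n$, $n\in\Z^d$, is the real orthonormal basis of sines and cosines. The vectors $(\jb n^{-s-1}\phi_n,0)$ and $(0,\jb n^{-s}\phi_n)$ with $|n|\le N$ form an orthonormal basis $\cB_N$ of $E_N=P_N\cH^{s+1}$. The frequency of $e\in\cB_N$ is $n_e$.
\item $P_B=P_{2K}-P_K$ is the projection onto the block. Its range $E_B\subset E_N$ has the basis $\cB=\cB_{2K}\setminus\cB_K$.
\item $K^{c+}$ stands for $C_\epsilon K^{c+\epsilon}$ with $\epsilon>0$ arbitrarily small.
\end{itemize}

We use the standard product estimates \cite[Chapter 2]{BCD}. For $0<\sigma<\sigma'$, they give $\|fg\|_{H^\sigma}\lesssim\|f\|_{\cC^{\sigma'}}\|g\|_{H^\sigma}$, and $\|f^k\|_X\lesssim\|f\|_{L^\infty}^{k-1}\|f\|_X$ for $X=H^\sigma$ or $\cC^\sigma$. By Kolmogorov's criterion, the norm of $\vec\Psi$ in $C([0,1];\cC^\sigma\times\cC^{\sigma-1})$ has all moments when $\sigma<a$. Since $\Xi(t,x)$ has variance $O(K^{2s+d})$, Bernstein's inequality gives
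\begin{equation}\label{eq:Xi}
\|\Xi(t)\|_{L^p(\Omega;L^\infty)}\lesssim K^{s+\frac d2+}.
\end{equation}

\subsection{Linear estimates}

The group $\cS(t)$ has generator $(f,g)\mapsto(g,-\jb\nabla^2f-g)$. Its adjoint for $(\cdot,\cdot)$ is its conjugate by $(f,g)\mapsto(f,-g)$. Solving each mode explicitly gives
\begin{equation}\label{eq:S}
\|\cS(t)\|_{\cH^\sigma\to\cH^\sigma}+\|\cS(t)^*\|_{\cH^\sigma\to\cH^\sigma}\lesssim e^{-t/2},\qquad t,\sigma\in\R.
\end{equation}
For $e\in E_N$ we define two deterministic waves,
\[
\vec z_e(t)=\cS(-t)^*e,\qquad \vec g_e(t)=\cS(t)e .
\]
Then $L^*z_e=0$, where $L^*=\pt^2-\pt+1-\Delta$. For $h\in E_B$ with $|h|\le1$,
\begin{equation}\label{eq:z}
K\|z_h(t)\|_{L^2}+\|\nabla_{t,x}z_h(t)\|_{L^2}\lesssim e^{t/2}K^{-s}.
\end{equation}
For fixed $n$, let $e$ run over the two basis vectors built from $\phi_n$. Then
\begin{equation}\label{eq:trace0}
\sum_ez_e(t,x)\,\pt g_e(t,x)=0 ,
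\end{equation}
because the sum is a multiple of an off-diagonal entry of the $2\times2$ matrix $\cS(-t)^*\cS(t)^*=\mathrm{Id}$.

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item[(i)] For $t\ge0$, the first component of $\cS(t)(0,F)$ is the convolution of $F$ with a measure of total variation $O(e^{-t/4})$.
\item[(ii)] For $r<\infty$ and any unit interval $I$,
\[
\|w\|_{L^2(I;L^r)}\lesssim\|\vec w\|_{L^\infty(I;\cH^1)}+\|Lw\|_{L^1(I;L^2)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The symbol is $e^{-t/2}\sin(t\omega_n)/\omega_n$, with $\omega_n^2=\frac34+|n|^2$. By the formulas of Poisson and Kirchhoff, $\sin(t|n|)/|n|$ is the symbol of a positive measure of mass $t$. The difference between the two quotients is $O((1+t)\jb n^{-2})$. This is square summable for $d\le3$, so its kernel has $L^1$ norm $O(1+t)$.

(ii) For $d=2$ this is the Sobolev embedding. For $d=3$ it follows from the Strichartz estimate with $\frac1q+\frac3r=\frac12$ and $q>2$ \cite[Theorem 2.6]{Tao}. That estimate holds on the torus by finite speed of propagation, and the lower order terms of $L$ go to the right side.
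\end{proof}

\section{Non-linear estimates}

To prove $\mu_s\ll\rho_s$ we will perturb the solution just before time $0$. We include this perturbation from the start.

Fix a stationary solution and a pair $c=(c_0,c_1)$ of trigonometric polynomials, possibly zero. Let $\vartheta$ be smooth, equal to $1$ near $0$, and zero on $(-\infty,-1]$. For $\tau\in(0,1]$ and $t\le0$, put
\[
\chi(t)=\vartheta(t/\tau)(c_0+tc_1).
\]
Then $\vec\chi(0)=c$. Uniformly in $\tau$, the function $\chi$ is bounded in $L^\infty_t\cC^\sigma$ and $\pt\chi$ is bounded in $L^1_t\cC^\sigma$, for every $\sigma$. Let $u^\tau$ solve
\begin{equation}\label{eq:utau}
Lu^\tau+(u^\tau)^3=\sqrt2\,\jb\nabla^{-s}\xi+L\chi
\end{equation}
and agree with the stationary solution for $t\le-\tau$. In this section and in Section~\ref{sec:malliavin}, we abbreviate $u^\tau$ to $u$ and write
\[
u=\Psi+v,\qquad v=\chi+w,\qquad Lw+u^3=0 .
\]
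Constants may depend on $c$, but not on $\tau$ or $K$.

\subsection{Moment bounds}

A family of random variables $X(I)$, indexed by the unit intervals $I\subset(-\infty,0]$, is \emph{tempered} if $\sup_{I,\tau}\E|X(I)|^p<\infty$ for every $p$. This property is preserved by products and by exponentially weighted sums over earlier intervals.

\begin{proposition}\label{prop:moments}
For $0<\sigma<a$, the norms $\|\vec w\|_{L^\infty(I;\cH^{1+\sigma})}$ and $\|w\|_{L^\infty(I;\cC^\sigma)}$ are tempered. Moreover,
\begin{equation}\label{eq:duhamel}
\vec w(t)=-\int_{-\infty}^t\cS(t-r)\bigl(0,u^3(r)\bigr)\dd r .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: energy.} Fix $0<\sigma_0<\min(a,\frac12)$. Set
\begin{gather*}
\Phi=\Psi+\chi,\qquad R=1+\|\Psi\|_{\cC^{\sigma_0}}+\|\pt\Psi\|_{\cC^{\sigma_0-1}},\qquad\gamma=\|\pt\chi\|_{L^\infty},\\
E=\|\pt w\|_{L^2}^2+\|w\|_{H^1}^2+\|w\|_{L^4}^4 .
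\end{gather*}
Following the integration by parts in time of \cite{OP} (see also \cite{FTa}), we use the modified energy
\[
\cE=\tfrac12\|\pt w\|_{L^2}^2+\tfrac12\|w\|_{H^1}^2+\tfrac14\|w\|_{L^4}^4+\tfrac12\jb{w,\pt w}+\tfrac14\|w\|_{L^2}^2+\jb{\Phi,w^3}.
\]
It satisfies $C^{-1}E-CR^4\le\cE\le CE+CR^4$. A direct computation, justified by mollification, gives
\[
\frac{\mathrm d\cE}{\mathrm dt}=-\tfrac12E-\tfrac12\jb{w,u^3-w^3}-\jb{\pt w,3\Phi^2w+\Phi^3}+\jb{\pt\Phi,w^3}.
\]
The two middle terms are $O(R^3(1+E)^{3/4})$. For the last term, note that $\|w^3\|_{L^1}\lesssim E^{3/4}$ and $\|\nabla(w^3)\|_{L^1}\lesssim E$. Interpolation gives $\|w^3\|_{B^{1-\sigma_0}_{1,1}}\lesssim(1+E)^{1-\sigma_0/4}$. By duality and Young's inequality, for some $c'>0$,
\begin{equation}\label{eq:energy}
\frac{\mathrm d\cE}{\mathrm dt}\le(-c'+C\gamma)\,\cE+C(1+\gamma)R^{12/\sigma_0}.
\end{equation}
The map $w\mapsto(\Phi+w)^3$ is locally Lipschitz from $H^1$ to $L^2$. Hence \eqref{eq:energy} also shows that solutions with data in $\cH^1$ exist globally forward in time.

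Apply Gronwall's inequality from time $-m$. We have $\int\gamma\dd t\lesssim1$, and $e^{-c'm}\cE(-m)\to0$ in probability by stationarity. Therefore $\sup_IE$ is tempered, and so is $\|u^3\|_{L^\infty(I;L^2)}$. Letting $m\to\infty$ in Duhamel's formula gives \eqref{eq:duhamel}.

\textbf{Step 2: a first gain.} By Lemma~\ref{lem:linear}(ii), $\|w\|_{L^2(I;L^{12})}$ is tempered. The fractional Leibniz rule gives
\[
\|u^3\|_{H^{\sigma_0}}\lesssim\|u\|_{L^{12}}^2\|u\|_{W^{\sigma_0,3}},
\]
and $H^1\subset W^{\sigma_0,3}$. Thus $\|u^3\|_{L^1(I;H^{\sigma_0})}$ is tempered. By \eqref{eq:duhamel} and \eqref{eq:S}, so is $\|\vec w\|_{L^\infty(I;\cH^{1+\sigma_0})}$. Applying Lemma~\ref{lem:linear}(ii) to $\jb\nabla^{\sigma_0}w$ with $r>d/\sigma_0$, we find that $\|w\|_{L^2(I;L^\infty)}$ is tempered.

\textbf{Step 3: boundedness.} We have
\[
\|w^3\|_{H^1}\lesssim\|w\|_{L^\infty}^2\|w\|_{H^1},\qquad\|u^3-w^3\|_{L^\infty}\lesssim R^3(1+\|w\|_{L^\infty}^2).
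\]
Both quantities are tempered in $L^1(I)$. In \eqref{eq:duhamel}, the contribution of $w^3$ lies in $H^2\subset L^\infty$. The contribution of $u^3-w^3$ is bounded by Lemma~\ref{lem:linear}(i). So $\|w\|_{L^\infty(I\times\T^d)}$ is tempered.

\textbf{Step 4: full regularity.} Use $\|u^3\|_{H^\sigma}\lesssim\|u\|_{L^\infty}^2\|u\|_{H^\sigma}$ in \eqref{eq:duhamel}. Finitely many iterations give the $\cH^{1+\sigma}$ bound for every $\sigma<a$. Lemma~\ref{lem:linear}(ii) then controls $\|w\|_{L^2(I;\cC^\sigma)}$ for every $\sigma<a$. Hence $\|u^3\|_{L^1(I;\cC^\sigma)}$ is tempered, and Lemma~\ref{lem:linear}(i) finishes the proof.
\end{proof}

\subsection{The commutator estimate}

\begin{lemma}\label{lem:comm}
Let $0<\sigma<\sigma'$. Then
\begin{align}
\|P_B(\Lambda(\varphi G)-\varphi\,\Lambda QG)\|_{L^2}&\lesssim K^{2s-\sigma}\|\varphi\|_{H^{1+\sigma}}\|G\|_{\cC^{\sigma'-1}},\label{eq:comm1}\\
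\|P_B(\varphi\,(1-Q)H)\|_{L^2}&\lesssim K^{-1-\sigma}\|\varphi\|_{H^{1+\sigma}}\|H\|_{L^\infty}.\label{eq:comm2}
\end{align}
\end{lemma}

\begin{proof}
Only the frequencies of $\varphi$ above $K/2$ contribute to \eqref{eq:comm2}, which proves that bound.

For \eqref{eq:comm1}, normalize both norms to $1$. Write $\varphi=\varphi_{\rm lo}+\varphi_{\rm hi}$ with $\varphi_{\rm lo}=P_{K/8}\varphi$. The contribution of $\varphi_{\rm lo}$ equals $P_B[\Lambda Q,\varphi_{\rm lo}]QG$. The convolution kernel $m$ of $\Lambda Q$ satisfies $\int|x||m(x)|\dd x\lesssim K^{2s-1}$. This contribution is therefore at most
\[
CK^{2s-1}\|\nabla\varphi\|_{L^2}\|QG\|_{L^\infty}\lesssim K^{2s-\sigma'}.
\]
Next, $\|\varphi_{\rm hi}\Lambda QG\|_{L^2}\lesssim K^{-1-\sigma}K^{2s+1-\sigma'}$. Finally, the part of $\varphi_{\rm hi}$ at dyadic frequency $M\gtrsim K$ only meets the frequencies $\lesssim M$ of $G$ in $P_B(\varphi_{\rm hi}G)$. A smooth projection of $G$ onto those frequencies is $O(M)$ in $L^\infty$. Thus $\|P_B(\varphi_{\rm hi}G)\|_{L^2}\lesssim\sum_{M\gtrsim K}M^{-\sigma}\lesssim K^{-\sigma}$.
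\end{proof}

\begin{proposition}\label{prop:K}
For $h\in E_B$ set
\[
\cK(h)=\int_{-\infty}^0\Bigl(\jb{\Lambda\pt z_h,u^3}+\jb{z_h,3u^2\,\Xi}\Bigr)\dd t .
\]
Then $\E\sup_{|h|\le1}|\cK(h)|\lesssim K^{-\kappa}$ for every $\kappa<\kappa_0$.
\end{proposition}

\begin{proof}
Since $s-1-a=\frac d2-2\le-\kappa_0$, we can choose $0<\sigma<\sigma'<a$ with $s-1-\sigma<-\kappa$. Call $F$ \emph{negligible} if
\[
\E\int_{-\infty}^0e^{t/2}\|P_BF(t)\|_{L^2}\dd t\lesssim K^{2s-\sigma}.
\]
By \eqref{eq:z}, the expectation of $\sup_{|h|\le1}|\int\jb{z_h,F}\dd t|$ is then $O(K^{-\kappa})$. We use Propositions~\ref{prop:C} and~\ref{prop:moments} together with H\"older's inequality. In particular,
\[
\|\pt v(t)\|_{L^p(\Omega;H^\sigma)}\lesssim1+\|\pt\chi(t)\|_{H^\sigma},
\]
and the right side has a bounded integral against $e^{t/2}\dd t$.

Integration by parts in time gives
\[
\cK(h)=\jb{\Lambda z_h(0),u^3(0)}-\int_{-\infty}^0\jb{z_h,\Lambda\pt(u^3)-3u^2\,\Xi}\dd t .
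\]
The boundary term is $O(K^{s-1-\sigma}\|u^3(0)\|_{H^\sigma})$. Put $\varphi_1=3v^2$, $\varphi_2=3v$ and $\varphi_3=1$. The $H^{1+\sigma}$ norms of these functions are tempered, and
\[
\Lambda\pt(u^3)-3u^2\,\Xi=3\Lambda(u^2\pt v)+\sum_{j=1}^3\Bigl(\Lambda(\varphi_jG_j)-j\varphi_j\Psi^{j-1}\Xi\Bigr).
\]
The products $\varphi_jG_j$ are defined because the regularities $1+\sigma$ and $\sigma'-1$ have a positive sum. The Leibniz rule used here follows by mollifying $\Psi^j$ in space.

The first term on the right is negligible, since $\|u^2\pt v\|_{H^\sigma}\lesssim\|u^2\|_{\cC^{\sigma'}}\|\pt v\|_{H^\sigma}$. By Lemma~\ref{lem:comm} and \eqref{eq:Xi}, the $j$-th summand differs from $\varphi_j\cO_j$ by a negligible term. Here we used $s+\frac d2-1<2s$.

As $\cO_1=0$, it remains to estimate $\int\jb{z_h,\varphi_jLY_j}\dd t$ for $j=2,3$. Drop the indices. Because $L^*z=0$,
\[
z\,LY=\pt\bigl(z\,\pt Y-Y\pt z+zY\bigr)-\operatorname{div}\bigl(z\nabla Y-Y\nabla z\bigr).
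\]
Multiply by $\varphi$ and integrate by parts once. Let $\mathcal Y=\|\pt Y\|_{L^\infty}+K\|Y\|_{L^\infty}$. By \eqref{eq:z} and Bernstein's inequality,
\[
\Bigl|\int_{-\infty}^0\jb{z,\varphi LY}\dd t\Bigr|\lesssim K^{-s-1}\Bigl(\|\varphi(0)\|_{L^2}\,\mathcal Y(0)+\int_{-\infty}^0e^{t/2}\|\nabla_{t,x}\varphi\|_{L^2}\,\mathcal Y\dd t\Bigr).
\]
By Proposition~\ref{prop:C}, the right side has expectation $O(K^{-\kappa})$.
\end{proof}

\section{Equivalence and uniqueness of the stationary law}

The next proposition is proved in Section~\ref{sec:malliavin}.

\begin{proposition}\label{prop:ibp}
Let $\kappa<\kappa_0$. For every large dyadic $K$ and every $\tau\in(0,1]$, there are integrable random vectors $y\in E_N$ and $Z\in E_B$ with the following properties, uniformly in $\tau$.
\begin{enumerate}
\item[(i)] $\mathbb P(y\ne P_N\vec u^{\,\tau}(0))\lesssim K^{-1}$.
\item[(ii)] $|\E\,\partial_eF(y)|\le C_K\|F\|_\infty$ for all $e\in\cB_N$ and $F\in C_b^1(E_N)$.
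\item[(iii)] $\E|Z|\lesssim K^{-\kappa}$, and $\E\,\partial_hF(y)=\E[F(y)\,(y+Z,h)]$ for all $h\in\cB$ and $F\in C^1_b(E_N)$.
\end{enumerate}
\end{proposition}

\subsection{Existence}

Solve $Lv+(\Psi+v)^3=0$ with zero data at time $0$, and set $v=0$ for negative times. By \eqref{eq:energy} with $\chi=0$, the moments of $\|\vec v\|_{L^\infty(I;\cH^1)}$ are bounded uniformly over unit intervals $I$. Bounded sets for this norm are precompact in $C(I;L^4)$.

Average the laws of the time shifts of $(W-W(0),\vec\Psi,v)$ over shifts in $[0,m]$. These averages are tight, and any limit point as $m\to\infty$ is stationary. Convergence in $C(I;L^4)$ lets us pass to the limit in the equation. The limit has $\vec v\in L^\infty_{\rm loc}\cH^1$, hence $u^3\in L^\infty_{\rm loc}L^2$, and hence $\vec v\in C(\R;\cH^1)$. Independence of the future increments of $W$ from the past also passes to the limit. We thus obtain a stationary solution.

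\subsection{Absolute continuity}

Fix a stationary solution, with stationary law $\rho$. Let $\rho^\tau$ be the law of $\vec u^{\,\tau}(0)$, so that $\rho^\tau=\rho$ when $c=0$.

\begin{lemma}\label{lem:ac}
For $\kappa<\kappa_0$ we have $\|\rho^\tau-(\rho^\tau)^{[K]}\|_{\rm TV}\lesssim K^{-\kappa}$. The measures $\rho^\tau$, $0<\tau\le1$, are uniformly absolutely continuous with respect to $\mu_s$.
\end{lemma}

\begin{proof}
We use the classical Gaussian interpolation argument; compare \cite{Pis}. Let $T_r$ be the Ornstein--Uhlenbeck semigroup in the variables of $E_B$, with generator
\[
\mathcal A=\sum_{h\in\cB}\bigl(\partial_h^2-(y,h)\partial_h\bigr).
\]
For $F\in C_b^\infty(E_N)$, Mehler's formula gives $|\nabla_BT_rF|\le(e^{2r}-1)^{-1/2}\|F\|_\infty$. By Proposition~\ref{prop:ibp}(iii), $\E\,\mathcal AT_rF(y)=\E(\nabla_BT_rF(y),Z)$. Integrating over $r\in(0,\infty)$,
\[
|\E F(y)-\E\,T_\infty F(y)|\le\tfrac\pi2\|F\|_\infty\,\E|Z| .
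\]
The operator $T_\infty$ replaces the block by an independent Gaussian sample. Take $F$ depending only on the modes $|n|\le2K$, and use Proposition~\ref{prop:ibp}(i). This gives
\[
\|(\rho^\tau)^{[2K]}-(\rho^\tau)^{[K]}\|_{\rm TV}\lesssim K^{-\kappa}.
\]
The sequence $(\rho^\tau)^{[K]}$ is thus Cauchy in total variation, and its finite-dimensional marginals identify the limit as $\rho^\tau$. This proves the first claim.

Now fix a dyadic $M$ and let $D=\dim E_M$. By Proposition~\ref{prop:ibp}(ii), for large $K$ the law of $P_My$ has a density of bounded variation. By the Sobolev inequality, this density is bounded in $L^{D/(D-1)}$, uniformly in $\tau$. For Borel sets $A\subset E_M$ we obtain
\[
\mathbb P\bigl(P_M\vec u^{\,\tau}(0)\in A\bigr)\le C_K\operatorname{Leb}(A)^{1/D}+CK^{-1}.
\]
Here $K$ is arbitrarily large, and these marginals are tight by Proposition~\ref{prop:moments}. They are therefore uniformly absolutely continuous with respect to the Gaussian marginal. So, for each $M$, the measures $(\rho^\tau)^{[M]}$ have uniformly integrable densities with respect to $\mu_s$. The first claim, with $M\to\infty$, completes the proof.
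\end{proof}

Taking $c=0$ gives $\rho\ll\mu_s$ and the estimate of Theorem~\ref{thm:B} for $\rho$.

\subsection{Positivity of the density}

For $t\ge t_0$, the state $\vec u(t)$ is a measurable function of $\vec u(t_0)$ and of the increments of $W$ on $[t_0,t]$. This function is the same for all solutions. Indeed, $u$ is the linear solution with these data, which lies in $C_tL^6$, plus a remainder that is obtained uniquely in $C_t\cH^1$ by Picard iteration.

Equation \eqref{eq:utau} arises from \eqref{eq:main} by a deterministic Cameron--Martin shift of $W$ on $[-1,0]$. Hence $\rho^\tau\ll\rho$ for every $\tau$.

Let $u$ now denote the unperturbed stationary solution. By \eqref{eq:duhamel},
\[
\E\|\vec u^{\,\tau}(0)-\vec u(0)-c\|_{\cH^1}\lesssim\E\int_{-\tau}^0\|(u^\tau)^3-u^3\|_{L^2}\dd t\lesssim\tau .
\]
Thus $\rho^\tau$ converges weakly, as $\tau\to0$, to the translate $\rho_c$ of $\rho$ by $c$. By Lemma~\ref{lem:ac} and the Dunford--Pettis theorem, the densities converge weakly in $L^1(\mu_s)$. So $\rho^\tau(A)\to\rho_c(A)$ for every Borel set $A$, and therefore $\rho_c\ll\rho$.

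Let $A_+=\{\mathrm d\rho/\mathrm d\mu_s>0\}$. Apply the last conclusion to $c$ and to $-c$, and recall that $\mu_s$ is equivalent to its translates by $\pm c$. It follows that $A_+$ is invariant, up to $\mu_s$-null sets, under translation by every pair of trigonometric polynomials. By Fubini's theorem, its indicator is almost surely independent of any given finite set of modes. Kolmogorov's zero--one law gives $\mu_s(A_+)=1$. Hence $\mu_s\ll\rho$.

\subsection{Uniqueness}

Let $\rho_1,\rho_2$ be stationary laws. Both are equivalent to $\mu_s$ and invariant for the same transition kernel. Put $k=\mathrm d\rho_2/\mathrm d\rho_1$, and let $u$ be a stationary solution with law $\rho_1$.

Invariance of $\rho_2$ gives $\E[k(\vec u(0))\mid\vec u(t)]=k(\vec u(t))$ for $t\ge0$. The variables $k(\vec u(0))$ and $k(\vec u(t))$ have the same law. Equality in Jensen's inequality for the square root then shows that they agree almost surely. The event $\{k(\vec u(0))>1\}$ is therefore shift invariant and belongs to every $\mathcal F_t$, up to null sets.

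If this event had positive probability, conditioning on it would produce a stationary solution whose law is carried by $\{k>1\}$. That law is equivalent to $\mu_s$, so $k>1$ almost everywhere. This contradicts $\int k\dd\rho_1=1$. Hence $k\le1$, and so $k=1$. This completes the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.\qed

\section{Malliavin calculus on a frequency block}\label{sec:malliavin}

We prove Proposition~\ref{prop:ibp}. Take $K$ larger than the frequencies of $c$, so that $P_B\chi=0$, and set $T=10\log K$.

\subsection{Truncation}

Fix a small $\epsilon>0$ and put $\beta=K^{2\epsilon}$. Powers of $\beta$ and $T$ will be absorbed in the notation $K^{c+}$, and $\epsilon$ is chosen last. Let $f\in C_c^\infty(\R)$ satisfy $f(x)=x^3$ for $|x|\le K^\epsilon$, with $|f|\lesssim\beta^2$ and $|f'|+|f''|\lesssim\beta$.

Let $\tilde u$ solve \eqref{eq:utau} on $[-T,0]$, with $f(\tilde u)$ in place of the cube and with the same state as $u$ at time $-T$. Define
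\[
y=P_N(\tilde u,\pt\tilde u)(0),\qquad V=f'(\tilde u),\qquad\Omega_K=\Bigl\{\sup_{[-T,0]\times\T^d}|u|\le K^\epsilon\Bigr\}.
\]
On $\Omega_K$ we have $\tilde u=u$. By Proposition~\ref{prop:moments}, $\mathbb P(\Omega_K^c)\lesssim_qK^{-q}$ for every $q$. This proves (i).

\subsection{Adapted variations}

Let $\zeta$ be an adapted process on $[-T,0]$ with values in $P_NL^2$. Assume that $\vec\zeta(-T)=0$ and that $\pt^2\zeta$ is bounded by a deterministic constant. Define the high frequency response $\zeta^\sharp$ by
\[
L\zeta^\sharp+(1-P_N)\bigl(V(\zeta+\zeta^\sharp)\bigr)=0,\qquad(\zeta^\sharp,\pt\zeta^\sharp)(-T)=0 .
\]
Write $\|\zeta\|_*=\sup_te^{-t/2}\|\zeta(t)\|_{L^2}$. By \eqref{eq:S}, $\|\zeta^\sharp\|_*\lesssim\beta N^{-1}(\|\zeta\|_*+\|\zeta^\sharp\|_*)$. For large $K$ this gives
\begin{equation}\label{eq:sharp}
\|\zeta^\sharp\|_*\lesssim\beta K^{-1}\|\zeta\|_* .
\end{equation}
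The process $\delta=\zeta+\zeta^\sharp$ solves
\[
L\delta+V\delta=\sqrt2\,\jb\nabla^{-s}\eta,\qquad\eta=\tfrac1{\sqrt2}\jb\nabla^s\bigl(L\zeta+P_N(V\delta)\bigr),
\]
and $\eta$ is bounded and adapted.

Let $D_\zeta$ denote the derivative at $\lambda=0$ when $W$ is replaced by $W+\lambda\int\eta\dd t$ on $[-T,0]$. Since $f$ has bounded derivatives, the difference quotients of $\tilde u$ converge boundedly in $C_tL^2$. We obtain $D_\zeta\tilde u=\delta$ and $D_\zeta y=\vec\zeta(0)$. Differentiating Girsanov's formula gives Bismut's identity \cite{Bis},
\begin{equation}\label{eq:bismut}
\E\,D_\zeta X=\E[X\,I(\zeta)],\qquad I(\zeta)=\int_{-T}^0\jb{\eta,\mathrm dW}.
\end{equation}
It holds for every bounded, Lipschitz and G\^ateaux differentiable function $X$ of $(\tilde u,y)\in C_tL^2\times E_N$.

By It\^o's formula,
\[
\mathrm d(\vec\zeta,\vec\Psi)=\jb{L^*\zeta,\Xi}\dd t+\sqrt2\,\jb{\jb\nabla^s\pt\zeta,\mathrm dW}.
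\]
Since $L\zeta=L^*\zeta+2\pt\zeta$, we conclude that
\begin{equation}\label{eq:I}
I(\zeta)=(\vec\zeta(0),\vec\Psi(0))-\int_{-T}^0\jb{L^*\zeta,\Xi}\dd t+\frac1{\sqrt2}\int_{-T}^0\bigl\langle\jb\nabla^s\bigl(L^*\zeta+P_N(V\delta)\bigr),\mathrm dW\bigr\rangle .
\end{equation}

\subsection{Two families of variations}

Let $\theta$ be a smooth cutoff, zero on $(-\infty,-T]$ and equal to $1$ on $[-T+1,0]$, with derivatives bounded independently of $K$. For $e\in\cB_N$, the function $r_e=L^*(\theta z_e)$ is supported in $[-T,-T+1]$ and satisfies $\|r_e\|_{H^s}\lesssim e^{-T/2}=K^{-5}$. Its contribution to \eqref{eq:I} is
\[
\varrho_e=-\int\jb{r_e,\Xi}\dd t+\frac1{\sqrt2}\int\jb{\jb\nabla^sr_e,\mathrm dW},\qquad\E\varrho_e^2\lesssim K^{-10}.
\]

\emph{The free family.} For $e\in\cB_N$ take $\zeta=\theta z_e$. Write $D_e=D_{\theta z_e}$ and $\delta_e=\theta z_e+(\theta z_e)^\sharp$. Then $D_ey=e$, and
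\begin{equation}\label{eq:free}
I(\theta z_e)=(e,\vec\Psi(0))+\varrho_e+J_e,\qquad J_e=\frac1{\sqrt2}\int\jb{\jb\nabla^sP_N(V\delta_e),\mathrm dW}.
\end{equation}
By \eqref{eq:sharp} and the It\^o isometry,
\begin{equation}\label{eq:J}
\E J_e^2\lesssim\beta^2K^{2s}\jb{n_e}^{-2s-2}.
\end{equation}
Together with \eqref{eq:bismut}, this proves (ii).

\emph{The rotating family.} For $h\in E_B$ let $b_h$ solve
\[
L^*b_h=-P_N(\theta Vz_h),\qquad\vec b_h(-T)=0 .
\]
This process is adapted. Put $\zeta_h=\theta z_h+b_h$ and $Ah=\vec b_h(0)$. Then $D_{\zeta_h}y=h+Ah$, and \eqref{eq:I} gives
\begin{equation}\label{eq:rot}
I(\zeta_h)=(h+Ah,\vec\Psi(0))+\int\theta\jb{Vz_h,\Xi}\dd t+\varrho_h+M_h ,
\end{equation}
where
\[
M_h=\frac1{\sqrt2}\int\bigl\langle\jb\nabla^sP_N\bigl(V(b_h+\zeta_h^\sharp)\bigr),\mathrm dW\bigr\rangle .
\]
Duhamel's formula for $L^*$ reads $\vec b_h(t)=-\int_{-T}^t\cS(r-t)^*(0,P_N(\theta Vz_h)(r))\dd r$. It gives
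\begin{equation}\label{eq:A}
(Ah,e)=-\int\theta\jb{Vz_h,\Lambda\pt g_e}\dd t,\qquad\|Ah\|_{\cH^1}\lesssim\beta TK^{-s-1}|h| .
\end{equation}

We remove the random endpoint $Ah$ with the free family:
\[
\partial_hF(y)=D_{\zeta_h}[F(y)]-\sum_{e\in\cB_N}(Ah,e)\,D_e[F(y)].
\]
Apply \eqref{eq:bismut} to $F(y)$ and to $F(y)(Ah,e)$. The terms $(Ah,\vec\Psi(0))$ coming from \eqref{eq:rot} and \eqref{eq:free} cancel. We obtain the identity in (iii), with $Z=Z^1+Z^2+Z^3+Z^4$ given for $h\in\cB$ by
\begin{align*}
(Z^1,h)&=(\vec\Psi(0)-y,h)+\int\theta\jb{Vz_h,\Xi}\dd t, &(Z^2,h)&=\varrho_h+M_h,\\
(Z^3,h)&=-\sum_{e\in\cB_N}(Ah,e)(\varrho_e+J_e), &(Z^4,h)&=\sum_{e\in\cB_N}D_e(Ah,e).
\end{align*}

\subsection{Estimates of the four terms}

We will use the elementary bound
\begin{equation}\label{eq:sum}
\sup_{k\in\Z^d}\sum_{|n|\le N}\jb{n+k}^{-2}\lesssim K^{d-2+}.
\end{equation}

\emph{The term $Z^1$.} On $\Omega_K$, formula \eqref{eq:duhamel} and $P_B\chi=0$ give
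\[
(\vec\Psi(0)-y,h)=-(\vec w(0),h)=\int_{-\infty}^0\jb{\Lambda\pt z_h,u^3}\dd t .
\]
Hence, on this event,
\[
(Z^1,h)=\cK(h)-\int_{-\infty}^{-T+1}(1-\theta)\jb{z_h,3u^2\,\Xi}\dd t .
\]
By \eqref{eq:z} and \eqref{eq:Xi}, the supremum of the last integral over $|h|\le1$ has expectation $O(K^{-4})$. Proposition~\ref{prop:K} gives $\E\mathbf 1_{\Omega_K}|Z^1|\lesssim K^{-\kappa}$.

Since $|f|\lesssim\beta^2$, Duhamel's formula from time $-T$ gives the crude bound $\E|Z^1|^2\lesssim K^C$. By the Cauchy--Schwarz inequality, $\Omega_K^c$ contributes $O(K^{-1})$.

\emph{The term $Z^2$.} By Plancherel's theorem and \eqref{eq:sum},
\[
\sum_{h\in\cB}\|Vz_h(r)\|_{H^{-1}}^2\lesssim e^rK^{-2s-2}\sum_k|\hat V(r,k)|^2\sum_{|n|\le2K}\jb{n+k}^{-2}\lesssim e^rK^{d-2s-4+}.
\]
The Duhamel formula for $b_h$ in $\cH^0$ gives $\|b_h\|_*\lesssim\int_{-T}^0e^{-r/2}\|Vz_h(r)\|_{H^{-1}}\dd r$. Therefore $\sum_h\|b_h\|_*^2\lesssim K^{d-2s-4+}$. By \eqref{eq:sharp}, \eqref{eq:z} and $\#\cB\lesssim K^d$, the sum $\sum_h\|\zeta_h^\sharp\|_*^2$ obeys the same bound. The It\^o isometry yields
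\[
\E|Z^2|^2\lesssim K^{d-10}+\beta^2K^{2s}K^{d-2s-4+}\lesssim K^{d-4+}.
\]

\emph{The term $Z^3$.} We have $\|Ah\|_{\cH^1}^2=\sum_e\jb{n_e}^{-2s}(Ah,e)^2$. By the Cauchy--Schwarz inequality and \eqref{eq:A},
\[
|Z^3|^2\lesssim K^{-2s-2+}\sum_{e\in\cB_N}\jb{n_e}^{2s}(\varrho_e+J_e)^2 .
\]
From \eqref{eq:J} and \eqref{eq:sum} we get $\E|Z^3|^2\lesssim K^{d-4+}$.

\emph{The term $Z^4$.} Differentiating \eqref{eq:A},
\[
(Z^4,h)=-\int\theta\Bigl\langle f''(\tilde u)z_h,\ \sum_{e\in\cB_N}\bigl(\theta z_e+(\theta z_e)^\sharp\bigr)\Lambda\pt g_e\Bigr\rangle\dd t .
\]
The terms containing $\theta z_e$ cancel by \eqref{eq:trace0}. For the others, \eqref{eq:sharp} and \eqref{eq:S} give
\[
\|(\theta z_e)^\sharp(t)\|_{L^2}\lesssim e^{t/2}\beta K^{-1}\jb{n_e}^{-s-1},\qquad\|\Lambda\pt g_e(t)\|_{L^\infty}\lesssim e^{-t/2}\jb{n_e}^s .
\]
Using \eqref{eq:z} and taking the supremum over $|h|\le1$, we find
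\[
|Z^4|\lesssim\beta^2K^{-s-2}\sum_{|n|\le N}\jb n^{-1}\lesssim K^{d-3-s+}\lesssim K^{\frac d2-2+}.
\]

Since $\kappa<\kappa_0\le2-\frac d2$, the four bounds give $\E|Z|\lesssim K^{-\kappa}$ when $\epsilon$ is small enough. This proves Proposition~\ref{prop:ibp}.\qed

\section{Regularity of the stochastic symbols}

We prove Proposition~\ref{prop:C}. Let $\ell(\lambda,n)=\jb n^2-\lambda^2+i\lambda$ be the symbol of $L$. Separating the cases $\bigl||\lambda|-\jb n\bigr|\ge\frac12$ and $\bigl||\lambda|-\jb n\bigr|<\frac12$ shows that
\begin{equation}\label{eq:ell}
|\ell(\lambda,n)|\gtrsim(|\lambda|+\jb n)\,\bigl\langle|\lambda|-\jb n\bigr\rangle .
\end{equation}
The Gaussian field $\Psi$ is stationary in space and time. Its spectral density is
\[
S(\lambda,n)=\pi^{-1}\jb n^{-2s}|\ell(\lambda,n)|^{-2}.
\]
Thus $\int S(\lambda,n)\dd\lambda=\jb n^{-2s-2}$, and
\begin{equation}\label{eq:spec}
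\lambda^2S(\lambda,n)\lesssim\jb n^{-2s}\bigl\langle|\lambda|-\jb n\bigr\rangle^{-2}.
\end{equation}
Let $\nu_2=S$, and let $\nu_3=S*S$ be the convolution in $(\lambda,n)$. Since $2s+2>d$, the sequence $\jb k^{-2s-2}$ is summable, and
\begin{equation}\label{eq:nu}
\int\nu_j(\lambda,k)\dd\lambda\lesssim\jb k^{-2s-2},\qquad j=2,3 .
\end{equation}

All the symbols are stationary and lie in Wiener chaoses of order at most three. By hypercontractivity and Bernstein's inequality, a pointwise variance bound for a piece of frequency $\lesssim M$ implies the corresponding $L^p(\Omega;L^\infty)$ bound, with a loss of $M^{0+}$. It therefore suffices to estimate variances. We also use that symmetrizing a kernel does not increase its $L^2$ norm.

\subsection{The symbols $G_j$}

The case $j=1$ is the regularity of $\pt\Psi$. We have $G_2=\pt{:}\Psi^2{:}$ and $G_3=\pt{:}\Psi^3{:}+3\,\E[\Psi^2]\,\pt\Psi$, where $\E[\Psi^2]$ is a finite constant. The derivative $\pt{:}\Psi^j{:}$ has the multiplier $i(\lambda_1+\dots+\lambda_j)$, which is the symmetrization of $ij\lambda_1$. By \eqref{eq:spec} and \eqref{eq:nu}, its piece at frequency $M$ has variance at most
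\[
C\sum_{|n|\sim M}\sum_{n_1}\jb{n_1}^{-2s}\jb{n-n_1}^{-2s-2}.
\]
The terms with $|n_1|\gtrsim M$ contribute $O(M^{d-2s})$. The terms with $|n_1|\ll M$ contribute
\[
O\Bigl(M^{d-2s-2}\sum_{|n_1|\le M}\jb{n_1}^{-2s}\Bigr)=O(M^{d-2s}),
\]
because $d-2s<2$. As $d-2s=2(1-a)$, the claim for $G_j$ follows. In particular, the spatial Fourier coefficients of $\Psi^j$ are almost surely absolutely continuous in time.

\subsection{The symbols $Y_2$ and $Y_3$}

The fields $\Psi(t)$ and $\pt\Psi(t)$ are independent, so there is no contraction between $\Psi$ and $\Xi$. The first-chaos component of $\cO_3$ is therefore $3\,\E[\Psi^2]\,\cO_1=0$. Hence $\cO_j$ lies in the $j$-th chaos. Up to symmetrization, its multiplier is $ij\lambda_1q(n/K)\,m(n,n_1)$, where $n=n_1+\dots+n_j$ and
\[
m(n,n_1)=\jb n^{2s}-\jb{n_1}^{2s}\mathbf 1_{|n_1|\le N}.
\]
Let $(\lambda',k)$ be the total space-time frequency of the other $j-1$ factors. By \eqref{eq:ell} and \eqref{eq:spec}, the quantity $\E|\pt Y_j|^2+K^2\E|Y_j|^2$ is at most a constant times
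\[
\sum_k\sum_{\substack{n=n_1+k\\K/4\le|n|\le4K}}\iint\frac{m(n,n_1)^2\jb{n_1}^{-2s}\,\nu_j(\lambda',k)}{\bigl\langle|\lambda_1+\lambda'|-\jb n\bigr\rangle^2\,\bigl\langle|\lambda_1|-\jb{n_1}\bigr\rangle^2}\dd\lambda_1\dd\lambda' .
\]
Integrate in $\lambda_1$ and use \eqref{eq:nu}. The result is bounded by $C\sum_k\jb k^{-2s-2}\,\Sigma(k)$, where
\[
\Sigma(k)=\sup_{\lambda',\pm,\pm}\ \sum_{\substack{n=n_1+k\\K/4\le|n|\le4K}}\frac{m(n,n_1)^2\jb{n_1}^{-2s}}{\bigl\langle\lambda'\pm\jb n\pm\jb{n_1}\bigr\rangle^2}.
\]
Split this sum according to the integer part of the phase and apply Lemma~\ref{lem:count}. There are three cases. We write $x_+=\max(x,0)$.

\textbf{Case 1: $|k|\le K/8$.} Here $|n_1|\sim K$ and $|n_1|\le N$, so $|m|\lesssim K^{2s-1}|k|$. Each unit range of the phase contains $O(K^d\jb k^{2-d})$ points. Thus $\Sigma(k)\lesssim K^{2s-2+d}\jb k^{4-d}$, and these $k$ contribute
\[
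K^{2s-2+d}\sum_{|k|\le K}\jb k^{2-d-2s}\lesssim K^{2s-2+d+(2-2s)_++}.
\]

\textbf{Case 2: $K/8<|k|\le8K$.} Now $|m|\lesssim K^{2s}$. On a shell $\jb{n_1}\sim M\lesssim K$, each unit range of the phase contains $O(M^2)$ points. Summing over dyadic $M$ gives $\Sigma(k)\lesssim K^{4s+(2-2s)_++}$. Since $\sum_{|k|>K/8}\jb k^{-2s-2}\lesssim K^{d-2s-2}$, the contribution obeys the same bound as in Case 1.

\textbf{Case 3: $|k|>8K$.} Here $|n_1|\ge4K$ and $|m|\lesssim K^{2s}$. Counting in the variable $n$ gives $O(K^2)$ points in each unit range. So $\Sigma(k)\lesssim K^{2s+2}$, and the contribution is $O(K^{2s+2-2a})$.

Finally, $d-4+(2-2s)_+=-\min(2a,4-d)=-2\kappa_0$. In all three cases the variance is $O(K^{2s+2-2\kappa_0+})$, and Proposition~\ref{prop:C} follows.\qed

\section{Counting estimates}

The following bound is a form of the basic counting estimate of \cite{Bri}. Its two-dimensional analogue underlies the cubic estimates in \cite{LR}. We include the short proof.

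\begin{lemma}\label{lem:count}
Let $d\in\{2,3\}$, $M\ge1$ and $k\in\Z^d$. For either sign,
\[
\sup_{\lambda\in\R}\#\bigl\{n\in\Z^d:\ |n|\le M,\ |\jb{n+k}\pm\jb n-\lambda|\le1\bigr\}\lesssim M^2\Bigl(1+\frac M{\jb k}\Bigr)^{d-2}.
\]
\end{lemma}

\begin{proof}
For $d=2$, and for $k=0$, this is the trivial bound. Let $d=3$ and $k\ne0$. The phase is Lipschitz, and $\jb x=|x|+O(1)$. The count is therefore bounded by the volume of
\[
\bigl\{x\in\R^3:\ |x|\le M+1,\ \bigl||x+k|\pm|x|-\lambda\bigr|\le C\bigr\}.
\]
Use the coordinates $r=|x|$ and $r'=|x+k|$, and integrate over the angle around the axis $k$. The volume element becomes $2\pi rr'|k|^{-1}\dd r\dd r'$. On our set, $r\lesssim M$ and $r'\lesssim M+|k|$. For each $r$, the variable $r'$ lies in an interval of bounded length. The volume is thus $O(M^2(M+|k|)/|k|)$.
\end{proof}

\end{document}
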